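\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\htwo}{H^{2|2}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\G}{\mathcal G}
\newcommand{\F}{\mathcal F}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Wl}{W_{\mathrm{loc}}}

\begin{document}

\begin{center}
{\LARGE A logarithmic Sobolev inequality for the\\[1mm]
supersymmetric hyperbolic sigma model\\[1mm]
and a sharp threshold for exit times of\\[2mm]
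vertex-reinforced jump processes}\\[4mm]
{\small Claude. Autonomous unpublished manuscript}
\end{center}

\begin{abstract}
We prove that the $\htwo$ model on any finite weighted graph satisfies the logarithmic Sobolev inequality of the Gaussian free field, with the same constant, provided that currents are computed in the random network defined by the field. This follows from a factorization of entropy over the edges of the random spanning tree of the model, which we obtain by letting the vertex-reinforced jump process reveal the field. We deduce that the model is hypercontractive in its weights. On $\Z^d$, $d\ge3$, a single threshold then separates exponential from polynomial exit times of the process, and no interval of weights can share one nontrivial power law.
\end{abstract}

\section{Introduction and results}

\subsection{Entropy in the hyperbolic sigma model}

Zirnbauer \cite{Z} proposed the $\htwo$ model as a simplified field theory of the Anderson transition. We use it in probabilistic form. Let $(V,E)$ be a finite connected graph with weights $W_{ij}=W_{ji}>0$ on its edges, and put $W_{ij}=0$ for all other pairs. The field $u$ is an element of $\R^V$ modulo constants. It defines conductances $c_{ij}=W_{ij}e^{u_i+u_j}$, up to a common factor.

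\begin{definition}{\bf (Field and spanning tree)}
For a root $r\in V$, use the representative with $u_r=0$ and set
\begin{align}\label{eq:mu}
\mu_r(du)=\exp\Big(-\sum_{\{i,j\}\in E}W_{ij}(\cosh(u_i-u_j)-1)\Big)
\sqrt{\sum_{S}\prod_{e\in S}c_e}\ \prod_{i\ne r}\frac{e^{-u_i}\,du_i}{\sqrt{2\pi}},
\end{align}
where $S$ runs over the spanning trees. Given $u$, the random spanning tree $T$ has probability proportional to $\prod_{e\in T}c_e$.
\end{definition}

The measure $\mu_r$ has mass one (Fact \ref{fact:mix}). We write $\mu_r(f)$ for expectations. Directly from \eqref{eq:mu},
\begin{align}\label{eq:root}
\mu_j(du)=e^{u_j-u_i}\mu_i(du),\qquad i,j\in V.
\end{align}
Merkl, Rolles, and Tarr\`es \cite{MRT} identified $(u,T)$ with the long-time limit of the logarithmic local times and the last exit tree of the vertex-reinforced jump process.

\paragraph{Aim of this paper.}
The square root in \eqref{eq:mu} is nonlocal and log-convex, so the usual convexity criteria for functional inequalities do not apply. We show that sharp inequalities hold nevertheless, on every graph and for all weights, and we use them to study the phase transition. Put
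\begin{align}
\beta_k=\frac12\sum_{l\in V}W_{kl}e^{u_l-u_k},\qquad
\G_e=\sigma(\beta_k:k\notin e)\quad\text{for } e=\{i,j\}.
\end{align}
Conditioning on $\G_e$ leaves one degree of freedom, namely $u_j-u_i$. As usual, $\Ent_\mu f=\mu(f\log f)-\mu(f)\log\mu(f)$, and $\Ent_\mu(f|\G)$ is the same expression with conditional expectations.

\begin{theorem}{\bf (Entropy factorizes over the spanning tree)}\label{thm:fact}
For every root $r$ and every $f=f(u)\ge0$ with $f\log f$ integrable,
\begin{align}\label{eq:fact}
\Ent_{\mu_r}f\le\E\Big[\sum_{e\in T}\Ent_{\mu_r}(f|\G_e)\Big].
\end{align}
The same holds with variances in place of entropies for $f\in L^2(\mu_r)$.
\end{theorem}

If the graph is a tree, the gradients of $u$ are independent, and \eqref{eq:fact} is the classical tensorization inequality. In particular, the constant $1$ is optimal.

For a differentiable function $g$ of the field, the partial derivatives $\partial g/\partial u_x$ sum to zero. Let $I^g=(I^g_e)_{e\in E}$ be the electrical current in the network $c(u)$ that has these derivatives as its sources.

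\begin{theorem}{\bf (Logarithmic Sobolev inequality)}\label{thm:lsi}
For every root $r$ and every $g\in C^1$ with $g^2\log g^2$ integrable,
\begin{align}\label{eq:lsi}
\Ent_{\mu_r}(g^2)\le2\sum_{e\in E}\frac{\mu_r\big((I^g_e)^2\big)}{W_e}.
\end{align}
\end{theorem}

If $I^g$ were computed in the deterministic network $W$, this would be the inequality of Gross \cite{Gr} for the Gaussian free field. That field is the limit of the rescaled model at large weights, so the constant $2$ cannot be lowered.

\subsection{Vertex-reinforced jump processes}

The vertex-reinforced jump process (VRJP) $Y$ jumps from $i$ to $j$ at rate $W_{ij}L_j(t)$, where $L_j(t)-1$ is the time it has spent at $j$. Let $Z$ be the same process run with the clock $\sigma=\sum_i(L_i(t)^2-1)$. Sabot and Tarr\`es \cite{ST} proved that $Z$, started at $r$, can be generated by drawing $u$ from $\mu_r$ and then running a Markov jump process with rates $\frac12W_{ij}e^{u_j-u_i}$.

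\paragraph{History of the model.}
The process goes back to Werner and to Davis and Volkov \cite{DV}. On $\Z^d$ with constant weight $W$, the field is exponentially localized for small $W$ \cite{DS}; see also \cite{ACK,CZ}. It is delocalized for large $W$ if $d\ge3$ \cite{DSZ}. Sabot, Tarr\`es, and Zeng \cite{STZ} determined the law of $\beta$, and Sabot and Zeng \cite{SZ} characterized recurrence by a martingale built from it.

The work closest to ours is that of Poudevigne \cite{P}. He showed that convex functions of $\sum_xa_xe^{u_x-u_r}$, $a_x\ge0$, have expectations that decrease with the weights. Hence there is a unique critical weight $W_c$ for recurrence, and the VRJP is recurrent on recurrent networks. His comparison gives no rate. On $\Z^2$, power-law upper bounds for $\mu_0(e^{(u_x-u_0)/2})$ were proved by Kozma and Peled \cite{KP} and by Sabot \cite{S21}. Bounds on higher moments in terms of the resistance of a path appear in \cite{DMR}.

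The weights between the two perturbative regimes are less well understood. Finite regular trees have an intermediate phase \cite{WP}. For the related Wegner model in high dimension, a phase with singular continuous spectrum is proposed in \cite{AZ}. A quantitative comparison between $\htwo$ and the Anderson model with Cauchy potential is conjectured in \cite{S26}.

\paragraph{Current setup.}
The trajectory of $Z$ gradually determines $u$; the last stage of this convergence is the subject of \cite{MRT}. We follow the conditional law of $u$ from time zero on and attribute each loss of entropy to the edge on which it occurs. Thus the VRJP serves as a localization scheme in the sense of Eldan \cite{El} and Chen and Eldan \cite{CE}. Martingale proofs of the Gaussian inequality go back to \cite{CHL}, and factorization of entropy for spin systems is studied in \cite{CP}. The reduction to a single edge by conditioning on $\G_e$ is taken from \cite{P}. What makes the argument work is that the conditional jump rate across $e$ does not change when $\G_e$ is revealed.

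\subsection{Hypercontractivity in the weights}

Fix a nonzero vector $a\in[0,\infty)^V$ and let
\begin{align}
X=\sum_{x\in V}a_xe^{u_x-u_r},\qquad \|X\|_{p,W}=\mu_r(X^p)^{1/p},\quad p\in\R,
\end{align}
where $\mu_r$ has weights $W$ and $p=0$ means the geometric mean. Set
\[
\kappa_p=\max\Big\{\frac32,\frac{3+|2p-1|}{4}\Big\},\qquad\text{so that }\kappa_p=\frac32\text{ for }-1\le p\le2 .
\]

\begin{theorem}{\bf (Hypercontractivity)}\label{thm:hyper}
Let $\lambda\ge1$, $p'-1=\lambda(p-1)$, and $\kappa=\max\{\kappa_p,\kappa_{p'}\}$. If $W'_e+\kappa\ge\lambda(W_e+\kappa)$ for all $e\in E$, then
\begin{align}
\|X\|_{p',W'}\le\|X\|_{p,W}\quad\text{if }p>1,\qquad
\|X\|_{p',W'}\ge\|X\|_{p,W}\quad\text{if }p<1 .
\end{align}
\end{theorem}

The case $\lambda=1$ is Poudevigne's theorem for powers. The relation between $p$ and $p'$ is that of Gaussian hypercontractivity and of its reverse form \cite{Gr,Bo}. Note that $p'$ can be negative while $p$ is positive.

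\begin{corollary}{\bf (Strict monotonicity and a resistance bound)}\label{cor:res}
For $x\ne r$, let $\Theta(W)=\mu_r(e^{(u_x-u_r)/2})$. If $\lambda\ge1$ and $W'_e+\frac32\ge\lambda(W_e+\frac32)$ for all $e$, then
\begin{align}\label{eq:strict}
\Theta(W)\le\Theta(W')^\lambda .
\end{align}
Moreover, if $R(r,x)$ is the effective resistance for the conductances $W_e+\frac32$, $e\in E$, then
\begin{align}\label{eq:res}
\mu_r\big(e^{(u_x-u_r)/2}\big)\le e^{-R(r,x)/8}.
\end{align}
\end{corollary}

The bound \eqref{eq:res} holds on every graph, and $1/8$ is the value for the Gaussian free field. On subgraphs of $\Z^2$ with constant weight, it gives the power law of \cite{KP,S21} with the explicit exponent $1/(8\pi(W+\frac32))$.

\subsection{The transition on the lattice}

Let $d\ge3$, give all edges of $\Z^d$ the weight $W$, and let $\Lambda_L=\{-L,\dots,L\}^d$. Contract the complement of $\Lambda_L$ to a vertex $\partial$, adding the weights of parallel edges. Under $\mu_\partial$, set
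\[
\psi_L(x)=e^{u_x-u_\partial},\qquad \theta_L(W)=\mu_\partial\big(\psi_L(0)^{1/2}\big),\qquad
\Delta(W)=\limsup_{L\to\infty}\frac{-\log\theta_L(W)}{\log L}.
\]
Let $\tau_L$ be the time at which the VRJP $Y$ on $\Z^d$, started at $0$, first leaves $\Lambda_L$.

\begin{theorem}{\bf (Exponential or polynomial exit times)}\label{thm:lattice}
There is $\Wl\in(0,W_c]$ with the following properties. The constants $c,C,\delta>0$ depend on $d$ and $W$, and the bounds hold for all $L\ge2$ and $t>0$.
\begin{enumerate}
\item[(a)] If $W<\Wl$, then $\theta_L\le Ce^{-cL}$ and $\Prob(\tau_L\le e^{cL})\le Ce^{-cL}$.
\item[(b)] If $W>\Wl$, then
\begin{align}\label{eq:poly}
\mu_\partial\big(\psi_L(0)^{-\delta}\big)=\mu_\partial\big(\psi_L(0)^{1+\delta}\big)\le L^C,
\qquad \Prob(\tau_L>t)\le L^Ct^{-c}.
\end{align}
Furthermore, writing $\Var_{W'}$ for the variance at weight $W'$,
\begin{align}\label{eq:intvar}
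\int_W^\infty\Var_{W'}\big(\log\psi_L(0)\big)\frac{dW'}{W'+3/2}\le C\log L .
\end{align}
\item[(c)] The function $(W+\frac32)\Delta(W)$ is non-increasing. It is infinite for $W<\Wl$ and finite for $W>\Wl$. In particular, $\Delta$ is strictly decreasing wherever it is positive and finite.
\end{enumerate}
\end{theorem}

So, except possibly at one value of $W$, there is no regime of stretched exponential or other intermediate exit times. By (c), there is also no phase with a nonzero decay exponent that is independent of $W$, as one would expect from an attractive multifractal fixed point.

This falls short of full sharpness. We do not prove that $\Wl=W_c$, since our inequalities still allow an interval of recurrent weights on which $\Delta$ varies or vanishes. Parts (a) and (b) say nothing at $W=\Wl$.

\paragraph{How this paper is organized.}
Section \ref{sec:ent} proves Theorems \ref{thm:fact} and \ref{thm:lsi}. In Section \ref{sec:weights} we differentiate moments with respect to a weight and compare the result with \eqref{eq:lsi}; this gives Theorem \ref{thm:hyper} and Corollary \ref{cor:res}. Section \ref{sec:lattice} treats the lattice. Appendix \ref{app:ig} contains a one-dimensional computation, and Appendix \ref{app:facts} states the results we take from the literature.

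\section{Proof of the functional inequalities}\label{sec:ent}

\subsection{Coordinates adapted to an edge}

Let $H$ be the matrix with diagonal entries $2\beta_k$ and off-diagonal entries $-W_{kl}$. Then $He^u=0$ and
\[
\langle f,Hf\rangle=\sum_{\{k,l\}\in E}c_{kl}\big(f_ke^{-u_k}-f_le^{-u_l}\big)^2 .
\]
Hence the restriction $H_U$ to a proper subset $U\subset V$ is positive definite. The entries of its inverse are nonnegative and given by
\begin{align}\label{eq:paths}
H_U^{-1}(x,y)=\sum_{n\ge0}\ \sum_{\substack{x_0,\dots,x_n\in U\\ x_0=x,\ x_n=y}}
\frac{W_{x_0x_1}\cdots W_{x_{n-1}x_n}}{2\beta_{x_0}\cdots2\beta_{x_n}} .
\end{align}
We denote the inverse Gaussian density with mean one and shape $w>0$ by
\begin{align}
n_w(z)=\sqrt{\frac{w}{2\pi z^3}}\exp\Big(-\frac{w(z-1)^2}{2z}\Big),\qquad z>0.
\end{align}

\begin{lemma}{\bf (Edge coordinates)}\label{le:edge}
Let $e=\{i,j\}$ be a pair of distinct vertices, not necessarily an edge. Put $U=V\setminus e$ and $\zeta=e^{u_j-u_i}$. There are $\G_e$-measurable functions $A,B:V\to[0,\infty)$ and a positive $\G_e$-measurable variable $w=w_e\ge W_{ij}$ such that the following hold.
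\begin{enumerate}
\item[(a)] $e^{u_x-u_i}=A(x)+B(x)\zeta$ for all $x$, and both $2\beta_i-w\zeta$ and $2\beta_j-w/\zeta$ are $\G_e$-measurable. As functions of $\beta_U$, the quantities $A$, $B$, and $w-W_{ij}$ do not involve $W_{ij}$.
\item[(b)] The random walk in the network $c$, started at $x$, hits $j$ before $i$ with probability
\[
h(x)=\frac{B(x)\zeta}{A(x)+B(x)\zeta}.
\]
The effective conductance between $i$ and $j$ is $we^{u_i+u_j}$. If $e\in E$, then $\Prob(e\in T|u)=W_e/w_e$.
\item[(c)] Under $\mu_i$, the law of $\beta_U$ does not depend on $W_{ij}$, and given $\G_e$ the variable $\zeta$ has density $n_w$.
\end{enumerate}
\end{lemma}

\begin{proof}
On $U$, set $A=H_U^{-1}W_{Ui}$ and $B=H_U^{-1}W_{Uj}$. Put $A(i)=B(j)=1$ and $A(j)=B(i)=0$, and let
\[
w=W_{ij}+W_{iU}H_U^{-1}W_{Uj}.
\]
Solving $He^u=0$ on $U$ gives the formula for $e^{u_x-u_i}$. Inserting it in the definition of $\beta$ gives
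\begin{align}\label{eq:schur}
2\beta_i=W_{iU}H_U^{-1}W_{Ui}+w\zeta,\qquad 2\beta_j=W_{jU}H_U^{-1}W_{Uj}+w/\zeta .
\end{align}
This proves (a).

The function $h=Be^{u_j-u}$ is $c$-harmonic on $U$, with $h(i)=0$ and $h(j)=1$. Its flux at $i$ is $\sum_lc_{il}h(l)=we^{u_i+u_j}$. By Kirchhoff's formula \cite[Chapter 4]{LP}, $\Prob(e\in T|u)$ is $c_e$ divided by this effective conductance. This proves (b). Part (c) is Fact \ref{fact:beta}.
\end{proof}

For fixed $\beta_U$, every $\zeta>0$ defines a field with that value of $\beta_U$. We may therefore use $\beta_U$ and $y=\log\zeta$ as coordinates. By (c) and \eqref{eq:root}, the conditional density of $y$ given $\G_e$ is proportional to
\begin{align}\label{eq:ydens}
e^{-y/2-w\cosh y}\quad\text{under }\mu_i,\qquad e^{y/2-w\cosh y}\quad\text{under }\mu_j .
\end{align}
Taking $e=\{r,x\}$, we obtain the known identities
\begin{align}\label{eq:sym}
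\mu_r\big(e^{u_x-u_r}\big)=1,\qquad \mu_r\big(e^{p(u_x-u_r)}\big)=\mu_r\big(e^{(1-p)(u_x-u_r)}\big).
\end{align}

\subsection{Entropy along the trajectory}

Let $\Phi(x)=x\log x$ or $\Phi(x)=x^2$, and put
\[
\Ent^\Phi_\mu f=\mu(\Phi(f))-\Phi(\mu(f)),\qquad D(x',x)=\Phi(x')-\Phi(x)-\Phi'(x)(x'-x).
\]
In both cases $D$ is nonnegative and jointly convex. Until further notice, $f$ takes values in a compact subset of $(0,\infty)$.

Let $\Prob$ be the joint law of $u\sim\mu_r$ and $Z$. Let $\F_\sigma$ be generated by $Z$ up to time $\sigma$, and let $l(\sigma)=(l_k(\sigma))_{k\in V}$ be the local times of $Z$. Given $u$, the total jump rate at $k$ is $\beta_k$. The factors $e^{u_j-u_i}$ in the jump rates telescope along a path, so the density of the path up to time $\sigma$ depends on $u$ only through
\[
e^{u_{Z_\sigma}-u_r}\,e^{-\langle l(\sigma),\beta\rangle}.
\]
By Bayes' formula and \eqref{eq:root}, the law of $u$ given $\F_\sigma$ is $\mu_{Z_\sigma,l(\sigma)}$, where
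\begin{align}
\mu_{i,l}(du)=\frac{e^{-\langle l,\beta\rangle}\mu_i(du)}{\mu_i(e^{-\langle l,\beta\rangle})}.
\end{align}

Fix $e=\{i,j\}\in E$. By Lemma \ref{le:edge}, under $\mu_{i,l}$ and given $\G_e$, the density of $\zeta$ is proportional to
\begin{align}\label{eq:post}
\zeta^{-3/2}\exp\Big(-\frac w2\Big[(1+l_i)\zeta+\frac{1+l_j}{\zeta}\Big]\Big).
\end{align}
This is a rescaled inverse Gaussian density, and its mean does not involve $w$:
\begin{align}\label{eq:key}
\mu_{i,l}(\zeta|\G_e)=\rho_{ij}(l):=\sqrt{\frac{1+l_j}{1+l_i}} .
\end{align}
Consequently $Z$ jumps from $i$ to $j$ at rate $\frac12W_{ij}\rho_{ij}(l)$ given $\F_\sigma$, as it should. Moreover,
\begin{align}\label{eq:agree}
\mu_{j,l}=\frac{\zeta}{\rho_{ij}(l)}\,\mu_{i,l},\qquad\text{and }\mu_{j,l}\text{ and }\mu_{i,l}\text{ agree on }\G_e .
\end{align}

\begin{lemma}{\bf (Entropy production)}\label{le:prod}
With $m(i,l)=\mu_{i,l}(f)$,
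\begin{align}\label{eq:prod}
\Ent^\Phi_{\mu_r}f=\sum_{i,j\in V}\frac{W_{ij}}2\,\E\int_0^\infty1_{\{Z_\sigma=i\}}\,\rho_{ij}(l(\sigma))\,D\big(m(j,l(\sigma)),m(i,l(\sigma))\big)\,d\sigma .
\end{align}
\end{lemma}

\begin{proof}
The pair $(Z_\sigma,l(\sigma))$ is a Markov process with generator
\[
\mathcal Lg(i,l)=\partial_{l_i}g(i,l)+\sum_j\frac{W_{ij}}2\rho_{ij}(l)\big(g(j,l)-g(i,l)\big).
\]
Its rates are bounded on bounded time intervals. The function $m$ is $C^1$ in $l$, because $\beta$ has all moments. By \eqref{eq:agree},
\[
\partial_{l_i}m(i,l)=-\Cov_{\mu_{i,l}}(f,\beta_i)=-\sum_j\frac{W_{ij}}2\rho_{ij}(l)\big(m(j,l)-m(i,l)\big).
\]
Hence
\[
\mathcal L(\Phi\circ m)(i,l)=\sum_j\frac{W_{ij}}2\rho_{ij}(l)D\big(m(j,l),m(i,l)\big).
\]
Since $m(Z_\sigma,l(\sigma))=\E[f|\F_\sigma]$, Dynkin's formula identifies the right side of \eqref{eq:prod}, integrated only up to time $\sigma$, with $\E\,\Phi(\E[f|\F_\sigma])-\Phi(\mu_r(f))$.

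Given $u$, the process is irreducible and reversible for $e^{2u}$. Thus $l_k(\sigma)/l_r(\sigma)\to e^{2(u_k-u_r)}$ almost surely, and $u$ is $\F_\infty$-measurable. Martingale convergence as $\sigma\to\infty$ completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:fact}}

Fix $e=\{i,j\}\in E$, and let $K_e$ be the sum of the two terms of \eqref{eq:prod} indexed by $(i,j)$ and $(j,i)$.

\paragraph{Revealing $\G_e$.}
For $k\in e$, put $m_e(k,l)=\mu_{k,l}(f|\G_e)$. By \eqref{eq:post}, this depends on $l$ only through $l_i$ and $l_j$. By \eqref{eq:agree}, $m(i,l)$ and $m(j,l)$ are the averages of $m_e(i,l)$ and $m_e(j,l)$ with respect to the \emph{same} measure on $\G_e$. Joint convexity of $D$ gives
\[
D\big(m(j,l),m(i,l)\big)\le\mu_{i,l}\Big(D\big(m_e(j,l),m_e(i,l)\big)\Big).
\]
On $\{Z_\sigma=i\}$, the measure $\mu_{i,l(\sigma)}$ is the conditional law of $u$ given $\F_\sigma$. Therefore
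\begin{align}\label{eq:Ke}
K_e\le W_e\,\E[J_e],\qquad J_e=\int_0^\infty1_{\{Z_\sigma\in e\}}\Gamma_e(Z_\sigma,l(\sigma))\,d\sigma,
\end{align}
where $\Gamma_e(i,l)=\frac12\rho_{ij}(l)D(m_e(j,l),m_e(i,l))$ and $\Gamma_e(j,l)$ is defined symmetrically.

\paragraph{Watching the process on $e$.}
Erase the time that $Z$ spends outside $e$, and call the result $Z^e$. The variable $J_e$ is a function of $\beta_U$ and $Z^e$. Let $\xi_e$ be the first vertex of $e$ that $Z$ visits. Given $u$ and $\xi_e$, the process $Z^e$ is a two-state Markov chain started at $\xi_e$. By Lemma \ref{le:edge}(b), it jumps from $i$ to $j$ at rate
\[
\sum_k\frac{W_{ik}}2e^{u_k-u_i}h(k)=\frac{w_e}2\,\zeta,
\]
and likewise from $j$ to $i$ at rate $w_e/(2\zeta)$.

Next, $\Prob(\xi_e=i|u)=1-h(r)=A(r)e^{u_i-u_r}$. By \eqref{eq:root},
\[
\Prob(\xi_e=i,\ u\in du)=A(r)\,\mu_i(du).
\]
As $A(r)$ is $\G_e$-measurable, the law of $u$ given $\G_e$ and $\xi_e=i$ is $\mu_i(\cdot|\G_e)$. The same is true for $j$.

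In view of \eqref{eq:ydens}, we have shown that, given $\G_e$ and $\xi_e$, the pair $(\zeta,Z^e)$ is exactly the model on two vertices with weight $w_e$ and root $\xi_e$. By \eqref{eq:post}, the function $m$ of that model is $m_e$. Lemma \ref{le:prod}, applied to the two-vertex graph, therefore gives
\[
w_e\,\E[J_e|\G_e,\xi_e]=\Ent^\Phi(f|\G_e,\xi_e).
\]
Inserting this in \eqref{eq:Ke} and summing over the edges yields
\begin{align}\label{eq:strong}
\Ent^\Phi_{\mu_r}f\le\sum_{e\in E}\E\Big[\frac{W_e}{w_e}\Ent^\Phi(f|\G_e,\xi_e)\Big].
\end{align}

\paragraph{Conclusion.}
Inequality \eqref{eq:strong} extends to all $f\ge0$ with $\Phi(f)$ integrable. Indeed, apply it to $(f\wedge n)\vee n^{-1}$ and use dominated convergence; the conditional terms are dominated by Jensen's inequality. For the variance, signed $f$ are handled by truncating and adding a constant.

Jensen's inequality also gives $\E[\Ent^\Phi(f|\G_e,\xi_e)|\G_e]\le\Ent^\Phi(f|\G_e)$. Since $W_e/w_e$ is $\G_e$-measurable and equals $\Prob(e\in T|u)$, the theorem follows. \rule{0.5em}{0.5em}

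\subsection{Proof of Theorem \ref{thm:lsi}}

Let $\nabla_e$ denote the derivative in $y=\log\zeta$ at fixed $\beta_U$. Lemma \ref{le:edge} gives $\nabla_e(u_x-u_i)=h(x)$. Let $\Delta_c$ be the nonnegative Laplacian of the network $c$, and let $\varphi$ solve $\Delta_c\varphi=(\partial g/\partial u_x)_{x\in V}$. Then $I^g_e=\pm c_e(\varphi_j-\varphi_i)$. The function $\Delta_ch$ equals $w_ee^{u_i+u_j}$ at $j$, the negative of this at $i$, and zero elsewhere. Hence
\begin{align}\label{eq:current}
\nabla_eg=\langle\Delta_c\varphi,h\rangle=w_ee^{u_i+u_j}(\varphi_j-\varphi_i)=\pm\frac{w_e}{W_e}I^g_e .
\end{align}
Both densities in \eqref{eq:ydens} have the form $e^{-v(y)}$ with $v''\ge w_e$. The Bakry--\'Emery criterion on the line \cite[Corollary 5.7.2]{BGL} gives
\[
\Ent(g^2|\G_e,\xi_e)\le\frac2{w_e}\E\big[(\nabla_eg)^2\big|\G_e,\xi_e\big].
\]
Inserting this in \eqref{eq:strong}, we obtain
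\begin{align}\label{eq:lsi2}
\Ent_{\mu_r}(g^2)\le2\sum_{e\in E}\mu_r\Big(\frac{W_e}{w_e^2}(\nabla_eg)^2\Big).
\end{align}
By \eqref{eq:current}, this is \eqref{eq:lsi}. \rule{0.5em}{0.5em}

\section{Proof of hypercontractivity}\label{sec:weights}

\subsection{Differentiating with respect to one weight}

The density \eqref{eq:mu} decays doubly exponentially. Hence all real moments of $X$ are finite, and they are smooth in $p$ and in the positive weights.

\begin{lemma}{\bf (Lower bound for the derivative)}\label{le:deriv}
For $e\in E$ and $p\notin\{0,1\}$,
\begin{align}\label{eq:deriv}
\frac1{p(1-p)}\,\frac{\partial}{\partial W_e}\mu_r(X^p)\ge\mu_r\Big(\frac{X^p(\nabla_e\log X)^2}{2w_e(w_e+\kappa_p)}\Big).
\end{align}
\end{lemma}

\begin{proof}
Use the notation of Lemma \ref{le:edge}, and put
\[
P(\zeta)=\sum_xa_x\big(A(x)+B(x)\zeta\big),\qquad Q(\zeta)=A(r)+B(r)\zeta .
\]
Then $X=P/Q$. By \eqref{eq:root}, $\mu_r(X^p)=\mu_i(F(\zeta))$ with $F=P^pQ^{1-p}$. Let $h_1=\zeta P'/P$ and $h_0=\zeta Q'/Q$; both lie in $[0,1]$. Since $P$ and $Q$ are affine,
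\[
\chi:=\nabla_e\log X=h_1-h_0,\qquad \zeta^2F''=-p(1-p)F\chi^2 .
\]
By Lemma \ref{le:edge}(a) and (c), the weight $W_e$ enters $\mu_i(F(\zeta))$ only through the parameter $w$ of $n_w$, and $\partial w/\partial W_e=1$. Lemma \ref{le:ig} gives, for fixed $\beta_U$,
\begin{align}\label{eq:cond}
\frac1{p(1-p)}\,\frac{d}{dw}\int Fn_w\,d\zeta\ge\frac2w\int\frac{F\chi^2}{3+2w(1+\cosh y)}\,n_w\,d\zeta .
\end{align}

It remains to bound the denominator on average. The function $\chi$ is a constant multiple of $\zeta/(PQ)$, and we may assume that the constant is not zero. Let $\langle\cdot\rangle$ denote expectation for the probability measure proportional to $F\chi^2n_w\,d\zeta$. In the variable $y$, its density is proportional to $q(y)e^{-w\cosh y}$ with $q=F\chi^2e^{-y/2}$. We compute
\[
(\log q)'=ph_1+(1-p)h_0+2(1-h_1-h_0)-\tfrac12 .
\]
This is affine in $(h_0,h_1)$, with values $\pm\frac32$ and $\pm(p-\frac12)$ at the corners of $[0,1]^2$. Thus
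\[
|(\log q)'|\le\ell:=\max\{\tfrac32,|p-\tfrac12|\}.
\]
Put $\tau=\tanh(y/2)$, so that $\tau\sinh y=\cosh y-1$ and $\tau'=(1-\tau^2)/2\le1-|\tau|$. Integration by parts yields
\[
w\langle\cosh y-1\rangle=\langle\tau'+\tau(\log q)'\rangle\le\langle1-|\tau|+\ell|\tau|\rangle\le\ell .
\]
Therefore $\langle3+2w(1+\cosh y)\rangle\le4w+3+2\ell=4(w+\kappa_p)$. By Jensen's inequality, the right side of \eqref{eq:cond} is at least
\[
\frac1{2w(w+\kappa_p)}\int F\chi^2n_w\,d\zeta .
\]
Now average over $\beta_U$. The derivative in \eqref{eq:cond} has a fixed sign, so Tonelli's theorem justifies this step after integration in $W_e$. Both sides of \eqref{eq:deriv} are continuous in $W_e$, and the claim follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm:hyper}}

Apply \eqref{eq:lsi2} to $g=X^{p/2}$:
\[
\Ent_{\mu_r}(X^p)\le p^2\sum_{e\in E}\mu_r\Big(\frac{W_e}{2w_e^2}X^p(\nabla_e\log X)^2\Big).
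\]
Since $w_e\ge W_e$, we have
\[
\frac{W_e}{w_e^2}\le\frac{W_e+\kappa_p}{w_e(w_e+\kappa_p)} .
\]
Lemma \ref{le:deriv} then gives
\begin{align}\label{eq:main}
\Ent_{\mu_r}(X^p)\le\frac p{1-p}\sum_{e\in E}(W_e+\kappa_p)\frac{\partial}{\partial W_e}\mu_r(X^p),
\end{align}
and all summands contribute nonnegatively.

The function $N(p,W)=\log\|X\|_{p,W}$ is smooth, also at $p=0$, and $\partial_pN=\Ent_{\mu_r}(X^p)/(p^2\mu_r(X^p))$. Thus, for $p\ne1$ and any $\kappa\ge\kappa_p$,
\begin{align}\label{eq:N}
\partial_pN\le\frac1{1-p}\sum_{e\in E}(W_e+\kappa)\,\partial_{W_e}N ,
\end{align}
where $p=0$ is covered by continuity.

By Lemma \ref{le:deriv}, $N$ is non-decreasing in each weight for $p<1$ and non-increasing for $p>1$. We may therefore assume that $W'_e+\kappa=\lambda(W_e+\kappa)$ for all $e$. For $1\le s\le\lambda$, set
\[
p(s)=1+s(p-1),\qquad W_e(s)=s(W_e+\kappa)-\kappa .
\]
Convexity of $p\mapsto\kappa_p$ gives $\kappa_{p(s)}\le\kappa$. Moreover,
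\[
s\frac{d}{ds}N(p(s),W(s))=(p(s)-1)\,\partial_pN+\sum_{e\in E}(W_e(s)+\kappa)\,\partial_{W_e}N .
\]
By \eqref{eq:N}, this is nonnegative if $p<1$ and nonpositive if $p>1$. Integrating from $1$ to $\lambda$ proves the theorem. \rule{0.5em}{0.5em}

\subsection{Proof of Corollary \ref{cor:res}}

Take $X=e^{u_x-u_r}$ and $p=\frac12$. Differentiating \eqref{eq:sym} at $p=\frac12$ shows that $\mu_r(X^{1/2}\log X)=0$. Hence $\Ent_{\mu_r}(X^{1/2})=-\Theta\log\Theta$. Along $W_e(s)=s(W_e+\frac32)-\frac32$, inequality \eqref{eq:main} reads
\[
-\log\Theta(W(s))\le s\frac{d}{ds}\log\Theta(W(s)).
\]
This says that $-s\log\Theta(W(s))$ is non-increasing on $[1,\infty)$. Together with the monotonicity of $\Theta$ in each weight, it proves \eqref{eq:strict}.

Now let $s\to\infty$. By \eqref{eq:mu} and the matrix-tree theorem, the density of $\sqrt s\,u$ at weights $W(s)$ converges pointwise to that of the Gaussian free field with conductances $W_e+\frac32$, pinned at $r$. By Scheff\'e's lemma, $\sqrt s\,(u_x-u_r)$ converges in law to a centered Gaussian variable with variance $R(r,x)$. Since $\mu_r(X)=1$,
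\[
-\log\Theta\ge1-\Theta=\tfrac12\mu_r\big((X^{1/2}-1)^2\big).
\]
Fatou's lemma gives $-\log\Theta(W)\ge\lim_{s\to\infty}\big(-s\log\Theta(W(s))\big)\ge R(r,x)/8$. \rule{0.5em}{0.5em}

\section{Proof for the lattice}\label{sec:lattice}

In the wired box, put $G=H_{\Lambda_L}^{-1}$, so that $\psi_L=GW_{\Lambda_L\partial}$. For $z\in\Lambda_L$, apply Lemma \ref{le:edge} with $i=\partial$ and $j=z$. By \eqref{eq:schur},
\begin{align}\label{eq:Gzz}
G(z,z)=\zeta/w,\qquad \zeta=\psi_L(z).
\end{align}
Given $\beta_{\Lambda_L\setminus\{z\}}$, the variable $\zeta/w$ has the law of the time at which a Brownian motion with drift $w>0$ first hits $1$. It is stochastically dominated by the hitting time without drift, whose moments of order $s<\frac12$ are finite. Using $G(z,z')^2\le G(z,z)G(z',z')$ and the Cauchy--Schwarz inequality, we obtain
\begin{align}\label{eq:apriori}
\mu_\partial\big(G(z,z')^s\,\big|\,\beta_{\Lambda_L\setminus\{z,z'\}}\big)\le C_s,\qquad 0<s<\tfrac12 .
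\end{align}

\subsection{A finite volume criterion}

The next lemma adapts the criterion of Aizenman, Schenker, Friedrich, and Hundertmark \cite{ASFH}. Fractional moments were applied to the present model in \cite{CZ}.

\begin{lemma}\label{le:crit}
For $0<s<\frac12$, there is $C_{d,s}$ such that the following holds. If
\begin{align}\label{eq:crit}
\epsilon:=C_{d,s}W^s(L+1)^{2(d-1)}\mu_\partial\big(\psi_L(0)^s\big)<1
\end{align}
for some $L\ge0$, then $\theta_N(W)$ decays exponentially in $N$.
\end{lemma}

\begin{proof}
Work in $\Lambda_N$, and take $x$ with $x+\Lambda_{L+2}\subset\Lambda_N$. Let $U=x+\Lambda_L$, let $U^\circ$ be its outer vertex boundary, and put $U'=\Lambda_N\setminus(U\cup U^\circ)$. Expand $\psi_N(x)$ into paths from $x$ to $\partial$ by \eqref{eq:paths}. Cut each path at its first and at its last visit to $U^\circ$. This gives
\[
\psi_N(x)=\sum_{z,z'\in U^\circ}\ \sum_{x'\in U'}\alpha(z)\,G(z,z')\,W_{z'x'}\,\psi'(x'),
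\]
where $\alpha(z)=(H_U^{-1}W_{Uz})(x)$ and $\psi'=H_{U'}^{-1}W_{U'\partial}\le\psi_N$.

Here $\alpha$ depends only on $\beta_U$, and $\psi'$ only on $\beta_{U'}$. By Fact \ref{fact:beta}(a), these two families are independent, and $\sum_z\alpha(z)$ has the law of $\psi_L(0)$. Take the power $s$, use subadditivity, and apply first \eqref{eq:apriori} and then independence. There are at most $C_d(L+1)^{2(d-1)}$ nonzero terms, so for a suitable $C_{d,s}$,
\[
\mu_\partial\big(\psi_N(x)^s\big)\le\epsilon\max_{x'\in x+\Lambda_{L+2}}\mu_\partial\big(\psi_N(x')^s\big).
\]
All these moments are at most one by \eqref{eq:sym}. Iterating from $x=0$ gives $\mu_\partial(\psi_N(0)^s)\le\epsilon^{\lfloor N/(L+2)\rfloor}$. Finally, $\mu_\partial(\psi_N(0))=1$ and H\"older's inequality give $\theta_N\le\mu_\partial(\psi_N(0)^s)^{1/(2-2s)}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:lattice}}

Let $\Wl$ be the supremum of all $W$ for which $\theta_L(W)$ decays exponentially. Since $\theta_L$ is non-decreasing in $W$, the decay is exponential for every $W<\Wl$. Lemma \ref{le:crit} with $L=0$ shows that $\Wl>0$. If $\theta_L\to0$, the VRJP is recurrent by Fact \ref{fact:rec}. Hence $\Wl\le W_c<\infty$.

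The edges of the wired box have weights $kW$ with integers $k\ge1$. If $\lambda\ge1$ and $W'+\frac32=\lambda(W+\frac32)$, then $kW'+\frac32\ge\lambda(kW+\frac32)$. So Theorem \ref{thm:hyper} and Corollary \ref{cor:res} apply with this $\lambda$.

\paragraph{Moments above the threshold.}
Let $W>\Wl$. Choose $W_0\in(\Wl,W)$ with
\[
\lambda:=\frac{W+3/2}{W_0+3/2}\le2,
\]
and choose $0<s<1-1/\lambda$. Then $s<\frac12$, and $\delta:=\lambda(1-s)-1$ lies in $(0,1)$. At weight $W_0$, condition \eqref{eq:crit} fails for every $L$. Theorem \ref{thm:hyper} with $p=s$ and $p'=-\delta$ gives
\[
\|\psi_L(0)\|_{-\delta,W}\ge\|\psi_L(0)\|_{s,W_0}\ge cL^{-2(d-1)/s}.
\]
Together with \eqref{eq:sym}, this proves the first part of \eqref{eq:poly}.

At $p=0$, inequality \eqref{eq:N} and $kW'+\frac32\le k(W'+\frac32)$ give
\[
\tfrac12\Var_{W'}\big(\log\psi_L(0)\big)\le\big(W'+\tfrac32\big)\frac{d}{dW'}\mu_\partial\big(\log\psi_L(0)\big).
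\]
By Jensen's inequality, $\mu_\partial(\log\psi_L(0))\le0$ at every weight. At weight $W$, it is at least $-C\log L$ by the negative moment bound. Integrating proves \eqref{eq:intvar}.

\paragraph{Exit times.}
Until time $\tau_L$, the VRJP on $\Z^d$ coincides with the VRJP on the wired box. Let $\sigma_L$ be the hitting time of $\partial$ for $Z$. The definition of the clock gives
\begin{align}\label{eq:clock}
2\tau_L\le\sigma_L\le\tau_L^2+2\tau_L .
\end{align}
The environment of the process started at $0$ has law $\mu_0=\psi_L(0)\mu_\partial$. Given $u$, the generator of $Z$ killed at $\partial$ is $-\frac12\psi_L^{-1}H_{\Lambda_L}\psi_L$, where $\psi_L$ acts by multiplication. So the total time spent at $x$, starting from $x$, is exponentially distributed with mean $2G(x,x)$.

Let $W>\Wl$. We have $\E[\sigma_L|u]\le2\sum_xG(x,x)$. Markov's and H\"older's inequalities and \eqref{eq:apriori} with $s=\frac14$ yield
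\begin{align*}
\Prob(\sigma_L>t)&\le\mu_\partial\Big(\psi_L(0)\min\Big\{1,\frac2t\sum_xG(x,x)\Big\}\Big)\\
&\le\|\psi_L(0)\|_{1+\delta,W}\,\big(CL^dt^{-1/4}\big)^{\delta/(1+\delta)} .
\end{align*}
With \eqref{eq:clock}, this completes the proof of (b).

Let $W<\Wl$, and use \eqref{eq:Gzz} with $z=0$. The time spent at $0$ is at most $\sigma_L$, so $\Prob(\sigma_L\le t|u)\le\min\{1,tw/\zeta\}$. Since $\mu_\partial(\zeta|w)=1$, we get for $t\ge1$
\[
\Prob(\sigma_L\le t)\le\mu_\partial\big(\min\{\zeta,tw\}\big)\le\mu_\partial\big(\min\{1,tw\}\big)\le\sqrt t\,\mu_\partial\big(\min\{1,\sqrt w\}\big).
\]
On the other hand,
\[
\mu_\partial\big(\zeta^{1/2}\big|w\big)=\sqrt{\frac w{2\pi}}\int_\R e^{-w(\cosh y-1)}dy\ge c\min\{1,\sqrt w\}.
\]
Therefore $\Prob(\sigma_L\le t)\le C\sqrt t\,\theta_L$. By \eqref{eq:clock}, $\Prob(\tau_L\le t)\le Ct\,\theta_L$ for $t\ge1$. This proves (a).

\paragraph{The exponent.}
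By \eqref{eq:strict}, the function $-(W+\frac32)\log\theta_L(W)$ is non-increasing in $W$ for each $L$. Divide by $\log L$ and take the upper limit. Part (a) gives $\Delta=\infty$ below $\Wl$. Above $\Wl$, we have $\theta_L\ge\|\psi_L(0)\|_{-\delta,W}^{1/2}\ge L^{-C}$, so $\Delta<\infty$. This proves (c). \rule{0.5em}{0.5em}

\begin{appendix}

\section{Differentiating the inverse Gaussian law}\label{app:ig}

Let $\gamma$ be the standard Gaussian density and $\bar\gamma(b)=\int_b^\infty\gamma$. Denote the Mills ratio by $M(b)=\bar\gamma(b)/\gamma(b)$.

\begin{lemma}\label{le:ig}
Let $F\in C^2(0,\infty)$, with $|F|+|F''|$ bounded by a polynomial in $z$ and $1/z$. Put $b=\sqrt w\,(z^{1/2}+z^{-1/2})$, so that $b^2=2w(1+\cosh\log z)$. Then
\begin{align}\label{eq:igder}
\frac d{dw}\int_0^\infty Fn_w\,dz=-\frac2w\int_0^\infty z^2F''(z)\big(1-bM(b)\big)n_w(z)\,dz,
\end{align}
and $1-bM(b)\ge1/(3+b^2)$.
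\end{lemma}

\begin{proof}
Put $b_-=\sqrt w\,(z^{1/2}-z^{-1/2})$. Then $e^{2w}\gamma(b)=\gamma(b_-)$ and $n_w(z)=\sqrt{w/z^3}\,\gamma(b_-)$. Differentiation in $z$ verifies that
\[
\int_z^\infty n_w(x)\,dx=\bar\gamma(b_-)-e^{2w}\bar\gamma(b),\qquad
\int_z^\infty xn_w(x)\,dx=\bar\gamma(b_-)+e^{2w}\bar\gamma(b).
\]
Hence
\[
\Pi(z,w):=\int_0^\infty(x-z)_+n_w(x)\,dx=(1-z)\bar\gamma(b_-)+(1+z)e^{2w}\bar\gamma(b).
\]
Using $(z-1)b_--(z+1)b=-4\sqrt{wz}$ and $1+z=b\sqrt{z/w}$, we find
\[
\partial_w\Pi=-2\sqrt{z/w}\,\gamma(b_-)\big(1-bM(b)\big)=-\frac{2z^2}w\big(1-bM(b)\big)n_w(z).
\]
Since $n_w$ has mean one, Taylor's formula gives
\[
\int_0^\infty Fn_w\,dz=F(1)+\int_0^\infty F''(z)\big(\Pi(z,w)-(1-z)_+\big)\,dz .
\]
The density $n_w$ decays exponentially in $z$ and in $1/z$. We may thus differentiate under the integral, which proves \eqref{eq:igder}.

Finally, $M(b)=\int_0^\infty e^{-bx-x^2/2}dx$, and integration by parts gives
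\[
0\le\int_0^\infty x^3e^{-bx-x^2/2}dx=b^2+2-(b^2+3)\,bM(b).
\]
This is the stated lower bound.
\end{proof}

\section{Results used from the literature}\label{app:facts}

\paragraph{Mixture representation.}

\begin{fact}[{\cite[Theorem 2]{ST}}]\label{fact:mix}
The measure $\mu_r$ is a probability measure. The process $Z$ started at $r$ is the mixture, over $u\sim\mu_r$, of the Markov jump processes with rates $\frac12W_{ij}e^{u_j-u_i}$.
\end{fact}

The normalization was first proved by supersymmetry in \cite{DSZ}.

\paragraph{The random potential.}
The following statements are from \cite{STZ} and \cite[Lemma 5]{SZ}; see also \cite{LW}. The potential used in those papers agrees with our $\beta$ at all vertices except the root.

\begin{fact}\label{fact:beta}
Let $u$ have law $\mu_r$.
\begin{enumerate}
\item[(a)] For $v\in[0,\infty)^V$ with $v_r=0$,
\[
\mu_r\big(e^{-\langle v,\beta\rangle}\big)=\exp\Big(-\sum_{\{k,l\}\in E}W_{kl}\big(\sqrt{(1+v_k)(1+v_l)}-1\big)\Big)\prod_{k\in V}\frac1{\sqrt{1+v_k}} .
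\]
In particular, for $U\subset V\setminus\{r\}$, the law of $\beta_U$ depends only on the weights inside $U$ and on the sums $\sum_{l\notin U}W_{kl}$, $k\in U$. The restrictions of $\beta$ to two disjoint such sets with no edge between them are independent.
\item[(b)] Let $j\ne r$, $U=V\setminus\{r,j\}$, and $w=W_{rj}+W_{rU}H_U^{-1}W_{Uj}$. Given $\beta_U$, the variable
\[
e^{u_j-u_r}=\frac{w}{2\beta_j-W_{jU}H_U^{-1}W_{Uj}}
\]
has density $n_w$.
\end{enumerate}
\end{fact}

\paragraph{Recurrence and transience.}

\begin{fact}\label{fact:rec}
On $\Z^d$ with constant weight, the variables $\psi_L(0)$ can be coupled to form a martingale. If its limit vanishes almost surely, the VRJP is recurrent {\rm\cite[Theorem 1]{SZ}}. For $d\ge3$, there is $W_c\in(0,\infty)$ such that the VRJP is recurrent for $W<W_c$ and transient for $W>W_c$ {\rm\cite{DSZ,ST,P}}.
\end{fact}

\end{appendix}

\end{document}
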